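\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\aa{\mathfrak a}
\def\eps{\varepsilon}
\def\rc{\rho_{\mathrm c}}
\def\nn{\mathfrak n}
\def\pp{\mathsf p}
\def\mm{\mathsf m}
\def\Tr{\operatorname{Tr}}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bE{\mathbb E}
\def\bW{\mathbb W}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\cJ{\mathcal J}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\bt{\mathbf t}
\def\bs{\mathbf s}

\begin{document}
\title{The specific free energy of dilute Bose gases to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free energy per unit volume of the three-dimensional dilute Bose gas in the thermodynamic limit has a complete asymptotic expansion in powers of $(\varrho\aa^3)^{1/6}$ and $\ln(\varrho\aa^3)$, where $\varrho$ is the density and $\aa$ the scattering length. The temperature may be any fixed multiple, different from one, of the critical temperature of the ideal gas. The interaction may be any radial repulsive potential of finite range, including hard spheres. In particular, we obtain matching upper and lower bounds for the Lee--Yang term of order $\aa^{3/2}$ in the condensed phase. The proof represents the gas exactly as a classical lattice field with a positive weight, whose action is given by a convergent cluster expansion.
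\end{abstract}

\section{Introduction and main result}

Let $\Lambda_L$ be the three-dimensional torus of side $L$, and let $V:[0,\infty)\to[0,\infty]$ be measurable, compactly supported and not almost everywhere zero. A gas of $N$ bosons is described by the operator
\begin{equation}\label{eq:H}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{1\le i<j\le N}V(|x_i-x_j|)
\end{equation}
on $L^2_{\rm sym}(\Lambda_L^N)$. For unbounded $V$ it is the monotone limit of the operators with potentials $\min\{V,k\}$, so hard spheres are included. We study the \emph{specific free energy}
\begin{equation}
f(\beta,\varrho)=-\lim_{\substack{N,L\to\infty\\ N/L^3=\varrho}}\frac1{\beta L^3}\ln\Tr e^{-\beta H_N}.
\end{equation}
For $V=0$ it equals
\[
f_0(\beta,\varrho)=\sup_{\mu\le0}\Big\{\mu\varrho+\frac1\beta\int_{\bR^3}\ln\big(1-e^{-\beta(k^2-\mu)}\big)\frac{dk}{(2\pi)^3}\Big\}.
\]
The ideal gas has critical density $\varrho_{\rm c}(\beta)=\zeta(3/2)(4\pi\beta)^{-3/2}$ and condensate density $\varrho_0=\max\{0,\varrho-\varrho_{\rm c}(\beta)\}$. Its inverse critical temperature $\beta_{\rm c}(\varrho)$ solves $\varrho_{\rm c}(\beta)=\varrho$.

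The solution of $-2\Delta\mathsf f+V\mathsf f=0$ in $\bR^3$ that tends to one at infinity equals $1-\aa/|x|$ for large $|x|$. This defines the scattering length $\aa>0$, and the gas is dilute if $\varrho\aa^3$ is small. Huang, Yang and Luttinger \cite{HYL} and Lee and Yang \cite{LY58,LY59} computed the first terms of $f$ in this limit and proposed schemes for computing further ones. Our main result is that there is an expansion to every order, on both sides of the transition.

\begin{theorem}\label{thm:main}
Let $V$ be as above. There are integers $k_j\ge0$ and smooth functions $c_{jk}$ on $(0,\infty)\setminus\{1\}$ such that, for every $K\ge2$ and as $\varrho\aa^3\to0$,
\begin{equation}\label{eq:main}
\begin{split}
f(\beta,\varrho)={}&f_0(\beta,\varrho)+4\pi\aa\,(2\varrho^2-\varrho_0^2)-\frac{16\sqrt\pi}{3\beta}(\aa\varrho_0)^{3/2}\\
&+\aa\varrho^2\Big[\sum_{j=2}^K\sum_{k=0}^{k_j}c_{jk}(\tau)\,(\varrho\aa^3)^{j/6}\ln^k(\varrho\aa^3)+o\big((\varrho\aa^3)^{K/6}\big)\Big],
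\end{split}
\end{equation}
uniformly for $\tau=\beta/\beta_{\rm c}(\varrho)$ in compact subsets of $(0,\infty)\setminus\{1\}$. If $\tau<1$ and $j$ is odd, then $c_{jk}(\tau)=0$.
\end{theorem}

\noindent{\it Remarks.}
\begin{enumerate}[label=\roman*)]
\item The term of order $\aa$ was established by Seiringer \cite{Sei} as a lower bound and by Yin \cite{Yin} as an upper bound. Basti, Boccato, Cenatiempo and Deuchert \cite{BBCD}, whose paper is our starting point, proved the upper bound for $V\in L^3$ with an error $\aa\varrho^2(\varrho\aa^3)^{1/7}$. Very recently, Brooks, Oldenburg and Saint Aubin \cite{BOS} obtained the Lee--Yang term of order $\aa^{3/2}$ as an upper bound for $V\in L^1$. That term had appeared before in a variational model \cite{NRS}, as an upper bound in the Gross--Pitaevskii limit \cite{BDS,CD}, and in the mean-field limit \cite{DNN}. Theorem~\ref{thm:main} adds the lower bound, hard cores, and all higher orders.
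\item At zero temperature, matching bounds are known to second order \cite{YY,FS,BBCOS} and an upper bound to third order \cite{BOSS}. See \cite{HHNST,HHST} for temperatures of order $\varrho\aa$.
\item Since $f$ is convex in $\varrho$ and $\beta f$ is concave in $\beta$, difference quotients show that \eqref{eq:main} can be differentiated once, term by term. Hence the chemical potential, the pressure, the energy and the entropy, defined by one-sided derivatives, also have complete expansions.
\item The coefficients $c_{jk}$ may depend on the shape of $V$. Each is determined by heat kernels of finitely many particles. We do not evaluate them, and we make no claim about convergence of the series or about $\tau=1$. The proof neither uses nor gives condensation in the thermodynamic limit, for which see \cite{OAI}.
\end{enumerate}

We now describe the proof. It uses no trial state and gives both bounds at once. There are three length scales: $\aa$, the thermal wavelength $\sqrt\beta$, and the healing length $(\varrho\aa)^{-1/2}$. For $\tau>1$ the chemical potential is positive, so the usual expansion in Brownian loops \cite{Gin} diverges. Beyond the healing length there is, in addition, a massless mode.

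We first perform an unsharp measurement of the field, averaged over cells slightly smaller than the healing length. The outcome is a classical lattice field with a \emph{positive} distribution. Large values of this field can therefore be discarded with Markov's inequality and a bound on the reduced density matrices. Given the outcome, the gas consists of Brownian paths that are cut into blocks, as in Nummelin's splitting of Markov chains \cite{Num}. Each block is either real or a non-interacting ghost of negative weight. The central observation, Lemma~\ref{lem:stab}, is that the ghosts suppress long paths whatever the repulsive interaction is. This gives a convergent cluster expansion for the action of the classical field. Block fields for bosons on a lattice were developed in \cite{BFKT}, and classical fields were derived in mean-field limits in \cite{LNR,FKSS}. For the formal reduction used in physics see \cite{AT}.

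The classical field resembles an XY model at very low temperature. The expansions for such models in \cite{BFLLS,GO} use reflection positivity, which is not available here. We instead bound the action below by a convex function of the modulus and the phase gradient, separate the vortices as in the Villain model \cite{FrSp}, and remove them with Pr\'ekopa's theorem. Finally, we vary the cell size in proportion to the healing length. The infrared integrals then stay fixed, and the form of the expansion follows from a scaling analysis at short distances only.

Section~\ref{sec:setting} reduces Theorem~\ref{thm:main} to a statement about the pressure in a finite box. The classical field is introduced in Section~\ref{sec:field}, its action is computed in Section~\ref{sec:action}, and its free energy in Section~\ref{sec:classical}. Appendices~\ref{app:exp}--\ref{app:prop} contain the proofs of several technical lemmas.

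\section{Setting}\label{sec:setting}

We measure lengths in units of $\sqrt\beta$. Then $\beta=1$, the critical density is $\rc=\varrho_{\rm c}(1)$, and the potential is
\[
V_\eps(x)=\eps^{-2}v(|x|/\eps),\qquad \eps=\aa/\sqrt\beta,\qquad v(s)=\aa^2V(\aa s).
\]
The function $v$ has scattering length one and vanishes on some interval $[a_0,\infty)$. On the bosonic Fock space over $L^2(\Lambda_L)$ we write $a,a^*$ for the annihilation and creation operators and $\Gamma(q)=\bigoplus_Nq^{\otimes N}$. With $z=e^\mu$ let
\[
\mathcal T=\bigoplus_Nz^Ne^{-H_N},\qquad Z_L=\Tr\mathcal T,\qquad p_L(\mu)=L^{-3}\ln Z_L,\qquad p(\mu)=\lim_{L\to\infty}p_L(\mu).
\]
Let $p_{\rm id}(\mu)$, $\mu\le0$, be the pressure of the ideal gas.

Divide $\Lambda_L$ into Neumann cells of side between $a_0\eps$ and $2a_0\eps$. Even with half the kinetic energy, two particles in a cell have energy at least $c\eps^{-2}$, so $k$ particles have at least $c\eps^{-2}\lfloor k/2\rfloor$. Hence
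\begin{equation}\label{eq:stable}
H_N\ge-\tfrac12\sum_i\Delta_i+c\eps^{-2}(N-CL^3\eps^{-3}).
\end{equation}
In particular $0\le p_L(\mu)\le C\eps^{-5}$ for $\mu\le2$, $L\ge1$ and small $\eps$.

A function with values in a Banach space \emph{has an expansion in $\eps$} if, for every $K$, it equals a finite linear combination of the functions $\eps^j\ln^k\eps$, $j\in\bZ$, $k\in\mathbb N_0$, up to $O(\eps^K)$.

\begin{prop}[Expansion of the pressure]\label{prop:p}
{\rm(a)} For $\nu>16\pi\rc$ the function $p(\nu\eps)$ has an expansion in $\sqrt\eps$, locally uniformly in $\nu$, with coefficients that are smooth in $\nu$. With $\rho_0=\nu/(8\pi)-2\rc$, the terms with a power of $\eps$ less than two are
\begin{equation}\label{eq:first}
p_{\rm id}(0)+\eps\,(\nu\rc-8\pi\rc^2+4\pi\rho_0^2)+\frac{(16\pi\eps\rho_0)^{3/2}}{12\pi}.
\end{equation}
{\rm(b)} For $\mu<0$ the function $p(\mu)$ has an expansion in $\eps$, locally uniformly in $\mu$, with smooth coefficients. The terms with a power less than two are $p_{\rm id}(\mu)-8\pi\eps\,p_{\rm id}'(\mu)^2$.
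\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rescaled density is $\rho=\rc\tau^{3/2}$, and $\eps^3=\varrho\aa^3/\rho$. By the equivalence of ensembles \cite{Rue,Rob}, $\beta^{5/2}f=\sup_\mu(\mu\rho-p(\mu))$. Let $\rho>\rc$. The coefficient of $\eps$ in $\nu\eps\rho-p(\nu\eps)$ has a nondegenerate maximum at $\nu=8\pi(\rho+\rc)$. There $\rho_0=\rho-\rc$, and the maximum equals $4\pi(2\rho^2-\rho_0^2)$. By concavity the supremum is attained near this point, so we may replace $p$ by a truncated expansion. By the implicit function theorem, the maximum of $\eps^{-1}(\nu\eps\rho-p+p_{\rm id}(0))$ is then a smooth function of $\rho$ and of the finitely many small quantities $\eps^{j/2}\ln^k\eps$, $j\ge1$. Taylor's formula gives \eqref{eq:main}. For $\rho<\rc$ we argue in the same way with part (b) and $p_{\rm id}''>0$.
\end{proof}

\subsection{Localization to a box of polynomial size}

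\begin{lemma}\label{lem:loc}
For $\mu\le1$, $L\ge C$ and small $\eps$ we have $|p_L(\mu)-p(\mu)|\le C\eps^{-5}L^{-1/2}$.
\end{lemma}

\begin{proof}
Let $Z^{\rm D}$ denote the partition function of a cube with Dirichlet conditions. For $1\le d\le L/2$ and all $j\in\mathbb N$,
\[
j^3\ln Z^{\rm D}_{L-d}(\mu)\le\ln Z_{jL}(\mu)\le j^3\ln Z^{\rm D}_{L+d}(\mu+Cd^{-2}).
\]
The first inequality follows by inserting walls. For the second, choose translates $\chi_i$ of a function supported in a cube of side $L+d$, with $\sum_{i\in\bZ^3}\chi_i^2=1$ and $|\nabla\chi_i|\le C/d$. Apply the second quantization of the isometry $g\mapsto(\chi_ig)_{i\in\{1,\dots,j\}^3}$ to the Gibbs state, and use the IMS formula, $V\ge0$ and the subadditivity of entropy. Thus $L^3p_L(\mu)$ and $L^3p(\mu)$ lie between the same two numbers. Using this also for $L\pm2d$ gives
\[
(L-2d)^3p(\mu-Cd^{-2})\le L^3p_L(\mu)\le(L+2d)^3p(\mu+Cd^{-2}).
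\]
Take $d=\sqrt L$, and use that $p$ is convex and increasing with $0\le p\le C\eps^{-5}$ on $(-\infty,2]$.
\end{proof}

\subsection{Local expansions in finite volume}

Fix $K\ge2$ and a compact interval $I\subset(16\pi\rc,\infty)$. For small $\delta>0$ and $\nu_0\in I$ we set
\begin{equation}\label{eq:par}
\begin{gathered}
m=\delta^{1/1001},\qquad M=|\ln\delta|,\qquad n=\lceil\delta^{-2K-10}\rceil,\\
\eps\in[\delta/4,\delta],\qquad|\nu-\nu_0|\le\delta,\qquad\mu=\nu\eps,\qquad R=m\eps^{-1/2},\qquad L=nR.
\end{gathered}
\end{equation}
The length $R$ will be the cell size. Note that $\eps R^2=m^2$ and $L/R=n$ do not vary with $\eps$. Constants $c,C$ may depend on $v$, $K$, $I$ and on the orders at which series are truncated, but not on $\delta,\eps,\nu,\nu_0$. An error is \emph{negligible} if it is smaller than any prescribed power of $\delta$ once those orders are large enough. Fixed powers of $L$ do not affect this property.

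\begin{prop}\label{prop:local}
Assume \eqref{eq:par}.
\begin{enumerate}[label={\rm(\alph*)}]
\item There is a finite set $\mathcal I\subset\bZ\times\mathbb N_0^2$, independent of $\delta$ and $\nu_0$, and there are numbers $c_{jki}(\delta,\nu_0)$ such that
\[
p_L(\nu\eps)=\sum_{(j,k,i)\in\mathcal I}c_{jki}(\delta,\nu_0)\,\nu^i\eps^{j/2}\ln^k\eps+O(\delta^K).
\]
\item For $\eps=\delta$ and $\nu=\nu_0$, the difference between $p_L(\nu\eps)$ and \eqref{eq:first} is, up to $o(\eps^{3/2})$, a fixed finite combination of functions $\eps^s\ln^k\eps$ with $s\notin\frac12\bZ$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:p}(a)]
By Lemma~\ref{lem:loc}, both statements hold for $p$ in place of $p_L$. Lemma~\ref{lem:glue} turns the local approximations into an expansion $\sum p_{jk}(\nu)\eps^{j/2}\ln^k\eps$, uniform on $I$. Comparing it with (a) by means of \eqref{eq:coeff}, we see that on each interval of length $\delta$ the function $p_{jk}$ is within $O(\delta^{K-j/2-1})$ of a polynomial of bounded degree. As $K$ is arbitrary, $p_{jk}$ is smooth by Campanato's characterization of H\"older spaces \cite{Cam}. Part (b) and the uniqueness of asymptotic expansions give \eqref{eq:first}.
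\end{proof}

Proposition~\ref{prop:p}(b) is proved in Section~\ref{sec:normal}, and Proposition~\ref{prop:local} in Section~\ref{sec:conclusion}.

\section{The classical field}\label{sec:field}

\subsection{Brownian paths and collisions}

Let $G_t$ be the kernel of $e^{t\Delta}$, and $G=e^\Delta$. Let $\bW^t_{x,y}$ be the Wiener measure, of mass $G_t(x-y)$, on paths from $x$ to $y$ of duration $t$. A \emph{bridge} is a path of duration one. For two bridges put
\[
\pp_{ij}=1-\exp\Big(-\int_0^1V_\eps(\omega_i(t)-\omega_j(t))\,dt\Big)\in[0,1].
\]
By the Feynman--Kac formula, $e^{-H_N}$ on $L^2(\Lambda_L^N)$ has the kernel $\int\prod_i\bW^1_{x_i,y_i}(d\omega_i)\prod_{i<j}(1-\pp_{ij})$.

For a bridge $\omega$ let $\nn(\omega)=1+\eps^2k$, where $k$ is the least number of intervals covering $[0,1]$ on each of which $\omega$ oscillates by at most $\eps$. For paths made of several bridges, let $\nn(\omega)$ be the sum over the bridges of $\omega$, and let $\pp(\omega,\omega')$ be the sum of $\pp_{ij}$ over the bridges $i$ of $\omega$ and $j$ of $\omega'$. The $a_0\eps$-neighbourhood of the difference of two bridges has volume at most $C\eps^3(k+k')$. Therefore
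\begin{equation}\label{eq:sausage}
\int\pp(\omega,\omega'+x)\,dx\le C\eps\,\nn(\omega)\,\nn(\omega').
\end{equation}
For a Brownian motion or a Brownian loop with $\ell$ bridges,
\begin{equation}\label{eq:expmom}
\bE\,e^{s\nn(\omega)}\le e^{Cs\ell}\qquad(0\le s\le c).
\end{equation}
By Jensen's inequality it suffices to take $s=c$. For Brownian motion the bound holds because successive exit times from balls of radius $\eps/2$ are independent and of order $\eps^2$. For a loop it follows by Cauchy--Schwarz, since each half has a bounded density with respect to Brownian motion.

To a connected graph $\mathcal C$ on $N\ge2$ points we associate the \emph{vertex}
\[
U_{\mathcal C}(\bx;\by)=\int\prod_{i=1}^N\bW^1_{x_i,y_i}(d\omega_i)\prod_{ij\in\mathcal C}(-\pp_{ij})
\]
of \emph{degree} $N-1$. There is also a one-body vertex $(z-1)G_1(x-y)$, of degree one. A \emph{composite vertex} is a product of vertices in which some final points $y_i$ are identified with initial points $x_j$, each variable at most once, so that the product is connected. Its degree is the sum of the degrees. It is a translation invariant function $w$ of all its distinct points, and $\|w\|_1$ denotes the integral of $|w|$ over all points but one. We write $\operatorname{diam}$ for the diameter of the set of points.

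\begin{lemma}\label{lem:few}
The following holds in $\bR^3$. The bounds on $\|w\|_1$ also hold in $\Lambda_L$.
\begin{enumerate}[label={\rm\roman*)}]
\item The two-body vertex satisfies $|U|\le C\eps(|x_1-x_2|^{-1}+|y_1-y_2|^{-1})e^{-c\operatorname{diam}^2}$. For $x_1\ne x_2$ and $y_1\ne y_2$,
\[
\lim_{\eps\to0}\eps^{-1}U=-8\pi\int_0^1dt\int d\xi\;G_t(x_1-\xi)G_t(x_2-\xi)G_{1-t}(\xi-y_1)G_{1-t}(\xi-y_2).
\]
\item A composite vertex of degree $d$ satisfies $|w|\le Ce^{-c\operatorname{diam}^2}$ and $\|w\|_1\le C\eps^{\max\{1,\,9d/10\}}$, with constants depending on $d$.
\item Let $w_1,\dots,w_k$ be composite vertices. Let $b$ be a smooth Banach space valued function of their relative coordinates, all of whose derivatives grow at most polynomially. Then $\int w_1\cdots w_k\,b$ has an expansion in $\eps$, uniformly for bounded $\nu$, with coefficients polynomial in $\nu$.
\end{enumerate}
\end{lemma}

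Let $\gamma^{(k)}(\bx;\by)=\langle a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\rangle$ be the reduced density matrices of the state $\mathcal T/Z_L$.

\begin{lemma}\label{lem:ruelle}
Under \eqref{eq:par} we have $0\le\gamma^{(k)}(\bx;\by)\le C^kk!$ for all $k\le\eps^{-1/4}$.
\end{lemma}

These two lemmas are proved in Appendices~\ref{app:few} and \ref{app:ruelle}.

\subsection{The measurement}

Fix an even function $0\le u\in C_c^\infty(\bR^3)$, positive on $[-2,2]^3$, with $\sum_{b\in\bZ^3}u(x-b)=1$. For $b\in\bZ_n^3=(\bZ/n\bZ)^3$ let $u_b(x)=u(x/R-b)$. For $\psi:\bZ^3_n\to\mathbb C$ let $F\psi=\sum_b\psi_bu_b$. We put
\[
r=R^{-2},\qquad P=R^{-3}FF^*,\qquad D=(1-(1-r)G)^{-1},\qquad B=rGD.
\]
Both $P$ and $B=\sum_{\ell\ge1}r(1-r)^{\ell-1}G^\ell$ are symmetric Markov kernels. We have $P\le CR^{-3}$, and $B\ge cR^{-3}$ on the support of $P$. For $R/2\le|x-y|\le R$ both kernels are of order $R^{-3}$. We can therefore fix $\theta\in(0,1/4]$, depending only on $u$, such that $\vartheta(x,y)=\theta P(x,y)/B(x,y)$ satisfies
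\begin{equation}\label{eq:theta}
c\,1(R/2\le|x-y|\le R)\le\vartheta(x,y)\le1/4.
\end{equation}
Define
\[
\varphi=\theta R^{-1}F\psi,\qquad\phi=\sqrt r\,(1+\theta P)^{-1}\varphi,\qquad q=1-r+r(1+\theta P)^{-1},
\]
and the nonnegative quadratic form $\mathbb M_\psi=e^{a^*(\phi)}\Gamma(q)e^{a(\phi)}$. Let $\mathbb P_0$ be the centred complex Gaussian law for $\psi$ with covariance $(\theta R)^{-1}(1+\theta R^{-3}F^*F)$. Under $\mathbb P_0$ the covariance of $\phi$ is $1-q$, and $\bE_0[\overline{\psi_b}\,\phi]=R^{-3}u_b$, and $s_0=\bE_0|\psi_b|^2\le C$. Evaluating between coherent states gives
\begin{equation}\label{eq:povm}
\bE_0\big[e^{\bar\lambda\psi_b+\lambda\overline{\psi_b}}\,\mathbb M_\psi\big]=e^{s_0|\lambda|^2}e^{\lambda a^*(R^{-3}u_b)}e^{\bar\lambda a(R^{-3}u_b)}.
\end{equation}
The case $\lambda=0$ shows that $\mathbb P(d\psi)=Z_L^{-1}\Tr[\mathbb M_\psi\mathcal T]\,\mathbb P_0(d\psi)$ is a probability measure. Comparing coefficients in \eqref{eq:povm}, and using Lemma~\ref{lem:ruelle} and $\int R^{-3}u_b=1$, we get for $k\le\eps^{-1/4}$
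\[
\bE|\psi_b|^{2k}\le\sum_{j=0}^k\binom kj^2j!\,s_0^j\,C^{k-j}(k-j)!\le C^kk!.
\]
Thus $\mathbb P(\|\psi\|_\infty>M)\le n^3e^{-cM^2}\le1/2$. Writing out the density of $\mathbb P_0$, we find
\begin{equation}\label{eq:Zrep}
\ln Z_L=n^3\ln\frac{\theta R}\pi+\ln\int_{\|\psi\|_\infty\le M}e^{-\theta R\|\psi\|_2^2+\|\varphi\|_2^2}\,\Xi(\psi)\,d\psi+O(1),
\end{equation}
where
\[
\Xi(\psi)=\det(1+\theta P)^{-1}\,e^{\langle\varphi,((1+\theta P)^{-1}-1)\varphi\rangle}\,\Tr[\mathbb M_\psi\mathcal T].
\]

\subsection{Chains and ghosts}

A \emph{chain} is an open or closed path of $\ell\ge1$ bridges, with marks on some of the junctions between consecutive bridges. The marks cut it into \emph{blocks}. For a block $i$ from $x$ to $y$ we put $\vartheta_i=\vartheta(x,y)$. A closed chain without marks counts as one block with $\vartheta_i=0$. Let $\mm$ be the complex measure on chains given by
\[
\sum_{\ell\ge1}\Big[\frac1\ell\int dx\,\bW^\ell_{x,x}+r\int dx\,dy\,\varphi(x)\overline{\varphi(y)}\,\bW^\ell_{x,y}\Big],
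\]
with each junction marked independently with probability $r$. The weight of a family of chains is
\begin{equation}\label{eq:Omega}
\Omega(\omega_1,\dots,\omega_k)=\sum_S\ \prod_{i\notin S}(-\vartheta_i)\prod_{j\in[S]}z(1-\pp_{jj})\prod_{\substack{j,j'\in[S]\\ j<j'}}(1-\pp_{jj'}).
\end{equation}
Here $S$ runs over all sets of blocks, $[S]$ is the set of bridges in these blocks, and $\pp_{jj}=0$ for now. The blocks outside $S$ are the ghosts.

\begin{lemma}\label{lem:chains}
We have $\Xi=\sum_{k\ge0}\frac1{k!}\int\Omega\,d\mm^{\otimes k}$.
\end{lemma}

\begin{proof}
On the $N$-particle sector, $\mathbb M_\psi$ is the symmetrization of
\[
\sum_k\frac1{k!}\binom Nk(|\phi\rangle\langle\phi|)^{\otimes k}\otimes q^{\otimes(N-k)}.
\]
Decompose the permutations in $\Tr[\mathbb M_\psi\mathcal T]$ into cycles. This gives the partition function of a gas of closed and open paths, with a kernel $q$ at each junction, and $\phi$ and $\bar\phi$ at the open ends. Now insert
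\[
q=(1-r)+r\sum_{j\ge0}(-\theta P)^j,\qquad\phi=\sqrt r\sum_{j\ge0}(-\theta P)^j\varphi.
\]
Apart from the unmarked loops, each path becomes a word in two letters, containing the first at least once. The first letter is an interacting block, whose a priori kernel is $B$. The second is the kernel $-\theta P$. The prefactor in $\Xi$ equals
\[
\exp\sum_{j\ge1}\Big[\frac1j\Tr(-\theta P)^j+\langle\varphi,(-\theta P)^j\varphi\rangle\Big]
\]
and supplies the words that contain only the second letter. Writing $\theta P(x,y)=\vartheta(x,y)B(x,y)$ turns each second letter into a non-interacting block of weight $-\vartheta$, which gives \eqref{eq:Omega}.

These rearrangements are allowed. Indeed, with $\theta P$ and $|\varphi|$ in place of $-\theta P$ and $\varphi$, the $N$-particle part of $\mathbb M_\psi$ has norm at most $C_\psi3^N$. The series of absolute values is then finite by \eqref{eq:stable}.
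\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
Regard $\Omega$ as a function of independent variables $\pp_{jj'}\in[0,1]$, $j\le j'$. Each of its partial derivatives of order $s\ge0$ is bounded by $2^sz^{2\ell}\prod_i(1-\vartheta_i)$, where $\ell$ is the total number of bridges and $i$ runs over all blocks.
\end{lemma}

\begin{proof}
Since $\Omega$ is affine in each variable, it suffices to treat $s=0$ and $\pp_{jj'}\in\{0,1\}$. Join two blocks, possibly equal, if they contain bridges with $\pp_{jj'}=1$. This defines a graph $\mathsf G$. If block $i$ has $\ell_i$ bridges and $x_i=\vartheta_iz^{-\ell_i}\in[0,1/4]$, then
\[
\Omega=z^\ell Z_{\mathsf G},\qquad Z_{\mathsf G}=\sum_{S\text{ independent in }\mathsf G}\ \prod_{i\notin S}(-x_i).
\]
We show by induction that $|Z_{\mathsf G}|\le\prod_i(1-x_i)$. If a vertex $o$ has a loop or is isolated, then $Z_{\mathsf G}$ equals $-x_oZ_{\mathsf G-o}$ or $(1-x_o)Z_{\mathsf G-o}$, and the claim follows. Otherwise let $\mathcal N\neq\emptyset$ be the set of its neighbours. Then
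\[
Z_{\mathsf G}=-x_oZ_{\mathsf G-o}+\prod_{i\in\mathcal N}(-x_i)\,Z_{\mathsf G-o-\mathcal N}.
\]
Since $x_i/(1-x_i)\le1/3$, its modulus is at most $(\frac13+\frac43\cdot\frac13)\prod_i(1-x_i)$. Finally, $z^{\ell_i}-\vartheta_i\le z^{2\ell_i}(1-\vartheta_i)$.
\end{proof}

\section{The effective action}\label{sec:action}

Throughout this section $\|\psi\|_\infty\le M$.

\subsection{Convergence of the cluster expansion}

Define $\overline\mm$ from $\mm$ by replacing $\varphi$ with $M/R$ and multiplying by $z^{2\ell}\prod_i(1-\underline\vartheta_i)$, where $\underline\vartheta$ is the lower bound in \eqref{eq:theta}. This positive measure is translation invariant. We claim that
\begin{equation}\label{eq:mbar}
\int\nn\,e^{cr\nn}\,d\overline\mm\le CM^2L^3.
\end{equation}
Along a marked Brownian motion the complete blocks are independent and have mean length $1/r$. Each has displacement in $[R/2,R]$ with probability at least $c$. So, up to probability $Ce^{-cr\ell}$, the first half of a path with $\ell$ bridges contains at least $cr\ell$ such blocks. The same holds for loops, by the bounded density of their first half. By H\"older's inequality, \eqref{eq:expmom} and $\mu\le Cm^2r$, the expectation of $\nn e^{cr\nn}z^{2\ell}\prod_i(1-\underline\vartheta_i)$ is at most $C\ell e^{-c'r\ell}$ if $c$ is small. The paths of length $\ell$ have total mass $L^3(\ell^{-1}G_\ell(0)+r^2M^2)$. Summing over $\ell$ gives \eqref{eq:mbar}.

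Define the connected weights $\Omega^{\rm c}$ by writing $\Omega$ as the sum, over all partitions of the chains, of products of $\Omega^{\rm c}$. Let $\Omega(s)$ be obtained from $\Omega$ by multiplying $\pp_{jj'}$ by $s_{ii'}$ whenever $j\in\omega_i$, $j'\in\omega_{i'}$ and $i\ne i'$. It factorizes when the $s_{ii'}$ between two groups of chains vanish. The forest formula \cite{BK,AR} therefore expresses $\Omega^{\rm c}$ as a sum over the trees $\mathsf T$ on $\{1,\dots,k\}$. The term of $\mathsf T$ is an average of $\prod_{ii'\in\mathsf T}\partial_{s_{ii'}}\Omega(s)$ over points $s$ with entries in $[0,1]$. By Lemma~\ref{lem:stab},
\[
\int|\Omega^{\rm c}|\,d|\mm|^{\otimes k}\le\sum_{\mathsf T}\int\prod_{ii'\in\mathsf T}2\pp(\omega_i,\omega_{i'})\,d\overline\mm^{\otimes k}.
\]
We integrate over the translates of the chains with \eqref{eq:sausage}, starting from the leaves. By \eqref{eq:mbar}, $L^{-3}\int\nn^d\,d\overline\mm\le CM^2(d-1)!\,(CR^2)^{d-1}$. The degrees $d_i$ of a tree satisfy $\sum_i(d_i-1)=k-2$, and $\sum_{\mathsf T}\prod_i(d_i-1)!\le4^k(k-2)!$ by Cayley's formula. Hence, for $k\ge2$,
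\begin{equation}\label{eq:cluster}
\frac1{k!}\int|\Omega^{\rm c}|\,d|\mm|^{\otimes k}\le M^2L^3\,(CM^2m^2)^{k-1}.
\end{equation}
It follows that $\Xi=\exp\sum_{k\ge1}\frac1{k!}\int\Omega^{\rm c}\,d\mm^{\otimes k}$, and that the terms with $k>k_0$ are negligible for large $k_0$.

\subsection{Reduction to finitely many graphs}\label{sec:graphs}

For $t\in[0,1]$ define $\Omega_t$ by replacing $\pp_{jj'}$ with $t\pp_{jj'}$ for $j\ne j'$, and setting $\pp_{jj}=(1-t)(1-1/z)$. Then $z(1-\pp_{jj})=1+t(z-1)$ and $\Omega_1=\Omega$. Multiplying out gives
\begin{equation}\label{eq:Omt}
\Omega_t=\sum_Et^{|E|}\prod_{e\in E}\kappa_e\prod_{i\text{ not met by }E}(1-\vartheta_i).
\end{equation}
Here $E$ is a set of pairs of bridges, with $\kappa_e=-\pp_{jj'}$, and of single bridges, with $\kappa_e=z-1$. The last product is over blocks. For $\Omega_t^{\rm c}$ only the sets $E$ that connect all chains occur.

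We fix the bridges in $E$ and sum over everything else. The result is expressed by the nonnegative kernels
\begin{equation}\label{eq:kernels}
Y=\sum_{j\ge0}(B-\theta P)^j,\quad\cG=(1-r)D+rDYD,\quad\mathcal A=\theta rDYF,\quad\cJ=\theta R^{-3}F^*YF.
\end{equation}
The part of a chain between two consecutive bridges of $E$ gives $(1-r)D$ if it has no mark, and $rDYD$ otherwise. The part from an open end to the nearest bridge of $E$ gives $\sqrt rDY\varphi=\mathcal A\psi$ or its complex conjugate. Thus the terms with $E\ne\emptyset$ are connected Feynman graphs, with the vertices of Section~\ref{sec:field}, lines $\cG$ and legs $\mathcal A\psi$. The terms with $E=\emptyset$, together with $\|\varphi\|_2^2$, give $\theta R\langle\psi,\cJ\psi\rangle+n^3e_R$, where
\begin{equation}\label{eq:eR}
n^3e_R=-\Tr\ln(1-(1-r)G)-\Tr\ln(1-B+\theta P).
\end{equation}

The kernels $D$ and $Y$ have masses $1/r$ and $1/\theta$. From $G_\ell\le C\ell^{-3/2}+CL^{-3}$ we get $B\le Cr$ pointwise, and then the kernel of $Y-1=(B-\theta P)Y$ is at most $Cr$. It follows that $\cG-1$ has a bounded kernel of mass at most $CR^2$, and that $\mathcal A1=1$. We split each line as $1+(\cG-1)$. The identity kernels glue the vertices into composite vertices $w_1,\dots,w_k$. We use the bound on the mass for the lines of a spanning tree, and the pointwise bound for the other lines. A connected graph is then a polynomial in $\psi,\bar\psi$ whose coefficients have $\ell^1$-norm at most
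\begin{equation}\label{eq:graph}
C\,n^3R\prod_{i=1}^kR^2\|w_i\|_1.
\end{equation}
By Lemma~\ref{lem:few} ii), this is at most $Cn^3Rm^d$ if the total degree is $d$.

For $k\le k_0$ we now replace $\Omega^{\rm c}_1$ by the Taylor polynomial in $t$ of order $J-1$. Since $\Omega^{\rm c}_t$ is a finite combination of products of weights $\Omega_t$, Lemma~\ref{lem:stab} bounds the integrated remainder by
\[
C\int\sum_{|E|=J}\prod_{e\in E}|\kappa_e|\,d\overline\mm^{\otimes k}.
\]
The integrand is bounded by a polynomial in the number of bridges. So chains with more than $R^2M^2$ bridges are negligible by \eqref{eq:mbar}. For the other chains we use $z^{2\ell}\prod_i(1-\underline\vartheta_i)\le2$. We obtain graphs with at most $k_0$ components, lines $\sum_{0\le\ell\le R^2M^2}G^\ell$, and legs bounded by $CM^3$. A vertex of degree $d$ uses at most $d^2$ elements of $E$, so the total degree is at least $\sqrt J$. The argument for \eqref{eq:graph} gives the bound $CL^{3k_0}M^Cm^{\sqrt J}$, which is negligible for large $J$. We have shown that, up to a negligible error,
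\begin{equation}\label{eq:finite}
\|\varphi\|_2^2+\ln\Xi=n^3e_R+\theta R\langle\psi,\cJ\psi\rangle+\operatorname{Re}\sum(\text{connected graphs}).
\end{equation}
The sum is finite, runs over a family independent of $\delta$, and contains all graphs of degree one.

\subsection{Dependence on the cell size}

The kernels \eqref{eq:kernels} are periodizations of kernels on $\bR^3$ that decay exponentially on the scale $R$, and the vertices have Gaussian decay. Up to negligible errors, we may therefore compute the contribution of each cell to \eqref{eq:finite} in $\bR^3$. Let $\mathfrak K$ be the space of smooth kernels on $\bR^3\times\bR^3$ that are invariant under joint translations by $\bZ^3$ and decrease rapidly in $x-y$, together with all derivatives. Let $\chi\in C_c^\infty(\bR^3)$ be even and equal to one near zero, and let $g_{\rm c}=\sum_{\ell\ge1}G_\ell$. The next lemma is proved in Appendix~\ref{app:prop}.

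\begin{lemma}\label{lem:prop}
The function $g_{\rm c}$ is smooth, and $g_{\rm c}(x)-(4\pi|x|)^{-1}$ decreases rapidly at infinity with all derivatives. Moreover,
\begin{align*}
(\cG-1)(x,y)&=g_{\rm c}(x-y)\,\chi\Big(\frac{x-y}R\Big)+\frac1R\,S_r\Big(\frac xR,\frac yR\Big),\\
(\mathcal A\psi)(x)&=\sum_b\mathsf a_r\Big(\frac xR-b\Big)\psi_b.
\end{align*}
The kernel $S_r\in\mathfrak K$, the Schwartz function $\mathsf a_r$, the rapidly decreasing sequence $\cJ(b-b')$ and the number $e_R-R^3p_{\rm id}(0)$ have asymptotic power series in $r$. The limit $\cJ_0$ of $\cJ$ is a symmetric Markov kernel, positive on nearest neighbours, and $\mathcal E(k):=\theta(1-\widehat\cJ_0(k))=k^2+O(|k|^4)$.
\end{lemma}

Let $\ell_*=\lceil m^{-1/100}\rceil$, and let $Q_b\subset\bZ_n^3$ be the cube of radius $\ell_*$ around $b$. Consider a real polynomial in $(\psi_b,\overline{\psi_b})_{b\in\bZ^3}$ that is invariant under $\psi\mapsto e^{i\alpha}\psi$, $\psi\mapsto\bar\psi$ and $b\mapsto-b$. Suppose that its coefficients are independent of $\delta$, polynomial in $\nu_0$, and rapidly decreasing in the positions of the variables. Keep the monomials supported in $Q_0$ and sum over all translates in $\bZ_n^3$. We call the result an \emph{admissible} polynomial. For $\|\psi\|_\infty\le M$ the monomials that were dropped are negligible.

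\begin{prop}[The effective action]\label{prop:action}
We have
\begin{equation}\label{eq:ZS}
\ln Z_L=n^3\Big[\ln\frac{\theta R}\pi+e_R\Big]+\ln\int_{\|\psi\|_\infty\le M}e^{-R\,\cS_\bt(\psi)}d\psi+O(1),\qquad\cS_\bt=\cS_0+\sum_\iota t_\iota\cS_\iota.
\end{equation}
The $t_\iota$ are finitely many monomials $(\nu-\nu_0)^iR^{-j}\ln^kR$, with $j\ge1$ or $j=k=0<i$. The $\cS_\iota$ are finite combinations of admissible polynomials with coefficients $1$ or $m^{2i}\ln^km$, $i\ge1$. Finally,
\begin{equation}\label{eq:S0}
\cS_0=\frac\theta2\sum_b\sum_{b'\in Q_b}\cJ_0(b-b')|\psi_b-\psi_{b'}|^2+m^2\cW_1+\sum_{i\ge2,\,k}m^{2i}(\ln m)^k\,\cW_{ik}
\end{equation}
with finitely many admissible $\cW_{ik}$. With $\Phi=\sum_b\mathsf a_0(\cdot-b)\psi_b$, the admissible polynomial $\cW_1$ is generated by
\begin{equation}\label{eq:W1}
\int u\,\Big[4\pi\big(|\Phi|^4+4\rc|\Phi|^2+2\rc^2\big)-\nu_0\big(|\Phi|^2+\rc\big)\Big]dx.
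\end{equation}
\end{prop}

\begin{proof}
In each graph we insert $1=\sum_bu_b$ at one of its points and consider the term $b=0$. At negligible cost we also insert a cutoff $\chi(\cdot/R)$ in the relative coordinates of each composite vertex. By Lemma~\ref{lem:prop}, the graph is then a sum of powers of $R$ times integrals of the form treated in Lemma~\ref{lem:scaling}, with $\lambda=R$. The function $w$ there is the product of the composite vertices, and the symbols are copies of $g_{\rm c}$. All remaining factors form a Schwartz function of the rescaled points. It has a power series in $r$, and takes values in the polynomials in $\psi,\bar\psi$, with any polynomially weighted $\ell^1$-norm.

Lemma~\ref{lem:scaling} gives an expansion in $1/R$, uniformly in $\eps$. By Lemma~\ref{lem:few} iii) each coefficient has an expansion in $\eps$, and by Lemma~\ref{lem:few} ii) only positive powers of $\eps$ occur. Substituting $\eps=m^2R^{-2}$, we obtain an expansion in $1/R$, uniform for $0<m\le1$. Its coefficients are polynomials in $\nu$ and in $m^{2i}\ln^km$, $i\ge1$.

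Now let $R\to\infty$ at any fixed $m\le1$. By \eqref{eq:graph}, a graph with $k$ composite vertices is $O(Rm^{2k})$ per cell. So no term grows faster than $R$, and the coefficient of $R$ is $O(m^{2k})$. This coefficient vanishes if some composite vertex has degree at least two.

It remains to find the coefficient of $R$ for the graphs of degree one. In the limit, $\cG$ becomes $1+g_{\rm c}$ and the legs become $\Phi$. A line from a vertex to itself gives $(G_{1-t}*G_t+G_{1-t}*g_{\rm c}*G_t)(0)=\rc$. The one-body vertex therefore contributes $m^2\nu\int u(|\Phi|^2+\rc)$. By Lemma~\ref{lem:few} i) and dominated convergence, the two-body vertex, with its symmetry factor $1/2$, contributes $-4\pi m^2\int u(|\Phi|^4+4\rc|\Phi|^2+2\rc^2)$. The symmetries are inherited from the graphs. The claim follows from \eqref{eq:Zrep}, \eqref{eq:finite} and the series for $\cJ$.
\end{proof}

\subsection{The normal phase}\label{sec:normal}

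\begin{proof}[Proof of Proposition~\ref{prop:p}(b)]
For $\mu$ in a compact subset of $(-\infty,0)$ no measurement is needed. We have $Z_L=\sum_k\frac1{k!}\int\Omega\,d\mm^{\otimes k}$ with $\mm=\sum_\ell z^\ell\ell^{-1}\int dx\,\bW^\ell_{x,x}$ and $\Omega=\prod(1-\pp_{jj'})$. The derivatives of $\Omega$ are bounded by one, and \eqref{eq:mbar} holds for $\mm$ with $r=1$. The arguments leading to \eqref{eq:finite} apply with $R=1$, $m=\sqrt\eps$ and $L$ a large power of $1/\eps$. With Lemma~\ref{lem:loc} they give $p=p_{\rm id}$ plus finitely many graphs, up to a negligible error. These graphs have no legs and no one-body vertices. Their lines $z(1-zG)^{-1}$ equal $z$ times the identity plus a Schwartz kernel that depends smoothly on $\mu$. Lemma~\ref{lem:few} iii), with values in a space of $C^j$ functions of $\mu$, gives the expansion. The graphs of degree at least two are $O(\eps^{9/5})$. Those of degree one give $-8\pi\eps\,p_{\rm id}'(\mu)^2+o(\eps)$, as above.
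\end{proof}

\section{Free energy of the classical field}\label{sec:classical}

Put $h=R^{-1/2}$ and $\bs=(h,\bt/h)$. Under \eqref{eq:par} we have $|\bs|\le m^{200}$. We now regard $\bs$ as a free parameter with $|\bs|\le m^{200}$ and $h>0$, and study
\[
\cZ(\bs)=\int_{\|\psi\|_\infty\le M}e^{-h^{-2}\cS_\bt(\psi)}d\psi.
\]
In this section $\rho_0=\nu_0/(8\pi)-2\rc$. Write $\cS_\bt$ as the first term of \eqref{eq:S0} plus $m^2\sum_b\cW_b$, where $\cW_b$ depends on $\psi$ in $Q_b$. Let $\mathcal U(\sigma)$ be the value of $\cW_b$ on the constant field $\sigma\ge0$. By \eqref{eq:W1}, it equals $4\pi(\sigma^2-\rho_0)^2$ plus a constant plus a polynomial with coefficients $O(m)$. So $\mathcal U$ has a unique minimizer $\sigma_\bt=\sqrt{\rho_0}+O(m)$ on $[0,M]$, and there
\begin{equation}\label{eq:well}
\mathcal U(\sigma)-\mathcal U(\sigma_\bt)\ge c(\sigma-\sigma_\bt)^2,\qquad|\sigma_\bt-\sigma_0|\le Cm^{-2}|\bt|\le h.
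\end{equation}
We write $\psi_b=\sigma_be^{i\alpha_b}$. For a nearest neighbour edge $e$, let $A_e\in(-\pi,\pi]$ be the increment of $\alpha$ along $e$ modulo $2\pi$.

\subsection{A convex minorant}

\begin{lemma}\label{lem:convex}
There is a function $\widehat\cS(\sigma,A)$, defined for all real $\sigma_b$ and $A_e$, with the following properties. It is translation invariant and even in $A$. The function $\widehat\cS-m^3(\|\sigma-\sigma_\bt\|_2^2+\|A\|_2^2)$ is convex and nonnegative. For $\|\psi\|_\infty\le M$,
\[
\cS_\bt(\psi)-\cS_\bt(\sigma_\bt)\ge\widehat\cS(\sigma,A),
\]
with equality if all $|\sigma_b-\sigma_\bt|$ and $|A_e|$ are at most $m^{11}$.
\end{lemma}

\begin{proof}
Expand $\cW_b$ around the constant field $\psi_b$. The linear term is $\sum_j\operatorname{Re}[a_j(\psi_b)(\psi_{b+j}-\psi_b)]$, where the $a_j$ are polynomials and $a_j=a_{-j}$ by reflection symmetry. Its sum over $b$ equals
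\[
\frac12\sum_{b,j}\operatorname{Re}\big[(a_j(\psi_b)-a_j(\psi_{b+j}))(\psi_{b+j}-\psi_b)\big].
\]
Hence $\sum_b\cW_b=\sum_b(\mathcal U(\sigma_b)+\widetilde\cW_b)$ with $|\widetilde\cW_b|\le CM^C\ell_*\sum_{e\subset Q_b}|\nabla_e\psi|^2$. The first term of \eqref{eq:S0} is a sum of nonnegative terms and contains $c\sum_e|\nabla_e\psi|^2$. We distribute this part, and the terms $m^2(\mathcal U(\sigma_b)-\mathcal U(\sigma_\bt))$, evenly over the cubes that contain the given edge or site. This gives
\begin{equation}\label{eq:sb}
\cS_\bt(\psi)-\cS_\bt(\sigma_\bt)=\sum_bs_b,\qquad s_b\ge c\ell_*^{-3}\Big[\sum_{e\subset Q_b}|\nabla_e\psi|^2+m^2\sum_{b'\in Q_b}(\sigma_{b'}-\sigma_\bt)^2\Big].
\end{equation}
Each $s_b$ depends only on $\psi$ in $Q_b$ and is invariant under phase rotations and conjugation.

Fix a spanning tree of $Q_0$ of depth at most $3\ell_*$ that contains the three edges from $0$ in the positive directions. Let $y_b$ consist of the numbers $\sigma_{b'}-\sigma_\bt$, $b'\in Q_b$, and the $A_e$ on the translated tree. Then
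\[
\tilde s(y_b):=s_b-m^3\Big[(\sigma_b-\sigma_\bt)^2+\sum_{i=1}^3A_{(b,b+e_i)}^2\Big]
\]
is a smooth function of $y_b$, even in $A$, with $\tilde s(0)=0$. Its derivatives of order at most three are bounded by $CM^C\ell_*^3\le m^{-1}$. For $e=(b,b')$ we have $A_e^2\le C(|\nabla_e\psi|^2+(\sigma_b-\sigma_\bt)^2+(\sigma_{b'}-\sigma_\bt)^2)$. So \eqref{eq:sb} gives $\tilde s(y)\ge m^3|y|^2$.

Consequently $\tilde s$ is convex on $|y|\le m^4$. Its tangent plane at a point $|y_0|\le m^{10}$ lies below $\tilde s$ on that ball. The plane is also at most $m^9|y|$, so it lies below $\tilde s$ for $|y|\ge m^4$. Let $\hat s$ be the supremum of these planes. Then $\widehat\cS=\sum_b\hat s(y_b)+m^3(\|\sigma-\sigma_\bt\|_2^2+\|A\|_2^2)$ has the required properties.
\end{proof}

\subsection{Removal of the vortices}

Let $\mathcal X$ be the space of gradients of real functions $\alpha$ on $\bZ_n^3$, with the measure $\prod_{b\ne0}d\alpha_b$, where $\alpha_0=0$. For $A^\perp\in\mathcal X^\perp$ define
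\[
\widehat\cZ(A^\perp)=2\pi\,e^{-h^{-2}\cS_\bt(\sigma_\bt)}\int_{\sigma>0}\prod_b\sigma_b\,d\sigma_b\int_{\mathcal X}e^{-h^{-2}\widehat\cS(\sigma,A+A^\perp)}dA.
\]
The field $A$ determines the phases of $\psi$ up to a global rotation, and it lies in $\mathcal X+2\pi\bZ^{\rm edges}$. Let $\mathbb L$ be the projection of $2\pi\bZ^{\rm edges}$ to $\mathcal X^\perp$. By Lemma~\ref{lem:convex}, $\cZ\le\sum_{A^\perp\in\mathbb L}\widehat\cZ(A^\perp)$.

Marginals of log-concave functions are log-concave \cite{Pre}. Therefore $e^{h^{-2}m^3\|A^\perp\|_2^2}\widehat\cZ(A^\perp)$ is log-concave. It is also even, so it is maximal at zero. An element of $\mathbb L$ is determined by its circulations $q_P$ around the plaquettes and $q_1,q_2,q_3$ along the three axes. They lie in $2\pi\bZ$, and $\|A^\perp\|_2^2\ge c\sum q_P^2+cn^{-1}\sum q_i^2$. Hence
\begin{equation}\label{eq:vortex}
\cZ\le Cn^{3/2}\big(1+Ce^{-ch^{-2}m^3}\big)^{3n^3}\widehat\cZ(0)\le Cn^{3/2}\widehat\cZ(0).
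\end{equation}

Consider the probability measure whose normalization is $\widehat\cZ(0)$. It is uniformly log-concave. By the Brascamp--Lieb inequality \cite{BL}, each coordinate of $y=(\sigma-\sigma_\bt,A)$ is sub-Gaussian around its mean, with variance parameter $h^2m^{-3}$. Integration by parts gives
\[
h^{-2}\,\bE[y\cdot\nabla\widehat\cS]=2n^3-1+\sum_b\bE\,\frac{\sigma_b-\sigma_\bt}{\sigma_b}\le3n^3,
\]
and $y\cdot\nabla\widehat\cS\ge2m^3\|y\|_2^2$. By translation invariance each mean is $O(hm^{-3/2})$. So the variables $\eta=h^{-1}(\sigma-\sigma_0,A)$ satisfy
\begin{equation}\label{eq:conc}
\mathbb P(\|\eta\|_\infty\ge m^{-2})\le Cn^3e^{-c/m}.
\end{equation}

Let $\Theta(\eta)$ be a product of smooth cutoffs, equal to one for $\|\eta\|_\infty\le m^{-2}$ and to zero for $\|\eta\|_\infty\ge2m^{-2}$. On its support there is equality in Lemma~\ref{lem:convex}, and different $\eta$ give different fields modulo a global phase. Inserting $\Theta$ in $\widehat\cZ(0)$ therefore gives a lower bound on $\cZ$. Together with \eqref{eq:vortex} and \eqref{eq:conc} we get
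\begin{equation}\label{eq:small}
\begin{split}
\ln\cZ&=-h^{-2}\cS_\bt(\sigma_0)+(2n^3-1)\ln h+n^3\ln\sigma_0+\ln\cZ_\Theta(\bs)+O(\ln n),\\
\cZ_\Theta(\bs)&=\int\Theta(\eta)\,e^{-\frac12\langle\eta,\cH\eta\rangle-\cV(\eta,\bs)}d\eta.
\end{split}
\end{equation}
Here $\cH$ is the Hessian of $\cS_0$ at $(\sigma_0,0)$. Regarding the polynomials as functions of $(\sigma-\sigma_0,A)$,
\[
\cV=\frac{\cS_0(h\eta)-\cS_0(0)}{h^2}-\frac12\langle\eta,\cH\eta\rangle+\sum_\iota\frac{t_\iota}h\,\frac{\cS_\iota(h\eta)-\cS_\iota(0)}h-\sum_b\ln\Big(1+\frac{h\eta_b}{\sigma_0}\Big).
\]

\subsection{Expansion around the Gaussian integral}

By conjugation symmetry, $\cH$ does not couple $\sigma$ and $\alpha$. By \eqref{eq:S0} and \eqref{eq:W1}, its Fourier multipliers on $[-\pi,\pi]^3$ are even, bounded in $C^2$, and of the form
\begin{equation}\label{eq:hess}
\begin{split}
\tfrac12\cH_\sigma(k)&=\mathcal E(k)+m^2W_\sigma(k)+O(m^4M^C),\qquad\quad W_\sigma(0)=16\pi\rho_0,\\
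\tfrac12\cH_\alpha(k)&=\sigma_0^2\mathcal E(k)+m^2W_\alpha(k)+O(m^4M^Ck^2),\quad W_\alpha(k)=O(k^2).
\end{split}
\end{equation}
The functions $W_\sigma,W_\alpha$ are smooth and independent of $\delta$. In particular $\cH_\sigma\ge c(k^2+m^2)$ and $\cH_\alpha\ge ck^2$.

Let $\Sigma$ be the covariance matrix of $\eta$ under the Gaussian weight, indexed by sites and edges. The $\ell^1$-norm of a kernel on $\bZ^3$, and hence of its periodization, is bounded by the $C^2$-norm of its multiplier. For $1/\cH_\sigma$ this gives $Cm^{-6}$. The multipliers $(e^{ik_i}-1)(e^{-ik_j}-1)/\cH_\alpha(k)$ are bounded in $C^2$ on each dyadic shell after rescaling, and $O(\ln n)$ shells meet the dual lattice. Thus
\begin{equation}\label{eq:Sigma}
\sup_i\sum_j|\Sigma_{ij}|\le m^{-7}.
\end{equation}

\begin{lemma}\label{lem:laplace}
There is an even polynomial $\Pi$, of degree bounded independently of $\delta$, such that for $|\bs|\le m^{200}$ with $h>0$ we have $|\Pi(\bs)|\le m^{100}$ and
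\[
\ln\cZ_\Theta(\bs)=\ln\int e^{-\frac12\langle\eta,\cH\eta\rangle}d\eta+n^3\Pi(\bs)+O(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:sb} at $\bt=0$ we can write $\cV=\sum_b\cV_b$, where $\cV_b$ depends on $\eta$ in $Q_b$, is smooth in $\bs$, and vanishes at $\bs=0$. A Taylor coefficient of order $j$ in $\bs$ is a polynomial in $\eta$ of degree at most $j+2$ and of parity $j$. Its coefficients have $\ell^1$-norm at most $C_j\ell_*^{j+2}$. On the support of $\Theta$, the Taylor remainders and their first derivatives are negligible.

Let $\langle\cdot\rangle$ be the expectation associated with $\cZ_\Theta(\bs)$, so that $\nabla_\bs\ln\cZ_\Theta=-n^3\langle\nabla_\bs\cV_0\rangle$. For a monomial $\mathcal O$, Gaussian integration by parts gives
\[
\langle\eta_i\mathcal O\rangle=\sum_j\Sigma_{ij}\,\langle\partial_j\mathcal O-\mathcal O\,\partial_j\cV\rangle,
\]
up to terms with a derivative of $\Theta$, which are negligible by \eqref{eq:conc}. We apply this identity repeatedly to all nonconstant monomials of order less than $J$ in $\bs$. Each step either lowers the degree in $\eta$ by two, or raises the order in $\bs$ by some $j'\ge1$ and the degree by at most $j'$. A term of order $j$ therefore has degree at most $j+3$ and arises after at most $2j+2$ steps. By \eqref{eq:Sigma} and $\|\eta\|_\infty\le2m^{-2}$, the terms of order $j$ are bounded in total by $C_jm^{-40(j+1)}|\bs|^j$. Those of order at least $J$ are negligible for large $J$.

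What remains is a polynomial in $\bs$ of size $O(m^{-40})$. It is odd, because order plus degree is odd for every term. We integrate along the segment from $0$ to $\bs$. At $\bs=0$ the cutoff is removed as in \eqref{eq:conc}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}\label{sec:conclusion}

Combining \eqref{eq:ZS}, \eqref{eq:small} and Lemma~\ref{lem:laplace}, with $h=R^{-1/2}$, we obtain
\begin{equation}\label{eq:final}
R^3p_L=e_R-Rn^{-3}\cS_\bt(\sigma_0)+\mathcal D+\Pi(\bs)+O(n^{-1}\ln n),
\end{equation}
where
\[
\mathcal D=\ln(2\theta\sigma_0)-\frac12\int_{[-\pi,\pi]^3}\ln(\cH_\sigma\cH_\alpha)\frac{dk}{(2\pi)^3}.
\]
The numbers $\sigma_0$ and $\mathcal D$ and the polynomial $\Pi$ depend only on $\delta$ and $\nu_0$. Since $\Pi$ is even, $\Pi(\bs)$ contains only integer powers of $R$. By Lemma~\ref{lem:prop}, the right side of \eqref{eq:final} is thus, up to $O(\delta^K)$, a combination of a fixed finite set of monomials $\nu^iR^j\ln^kR$. As $R=m\eps^{-1/2}$, this proves (a).

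For (b) let $\eps=\delta$ and $\nu=\nu_0$. By \eqref{eq:S0} and the implicit function theorem, $\sigma_0$ and $n^{-3}\cS_0(\sigma_0)$ have expansions in $m^2$. The latter begins with
\[
-m^2(\nu\rc-8\pi\rc^2+4\pi\rho_0^2).
\]
Next, scaling $k$ by $m$ and dominated convergence give
\[
-\frac12\int_{[-\pi,\pi]^3}\Big[\ln\Big(1+\frac{m^2W_\sigma}{\mathcal E}\Big)-\frac{m^2W_\sigma}{\mathcal E}\Big]\frac{dk}{(2\pi)^3}=\frac{(16\pi\rho_0)^{3/2}}{12\pi}\,m^3+o(m^3).
\]
By \eqref{eq:hess}, the rest of $\mathcal D$ has the form $d_0+d_1m^2+o(m^3)$. The terms $e_R-R^3p_{\rm id}(0)$ and $Rt_\iota n^{-3}\cS_\iota(\sigma_0)$ have the same form, with $d_0,d_1$ polynomials in $\ln\eps$. Finally $\Pi(\bs)=o(m^3)$.

We divide \eqref{eq:final} by $R^3=m^3\eps^{-3/2}$. Up to $o(\eps^{3/2})$ we obtain \eqref{eq:first}, plus polynomials in $\ln\eps$ times $\eps m^{2i}$ with $1\le i\le250$, $\eps^{3/2}m^{-3}$ and $\eps^{3/2}m^{-1}$. Since $m=\eps^{1/1001}$, none of these exponents lies in $\frac12\bZ$. \qed

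\appendix
\bigskip
\begin{center}\Large\textsc{Appendix}\end{center}

\section{Two lemmas on asymptotic expansions}\label{app:exp}

The first lemma is a variant of Campanato's argument \cite{Cam}.

\begin{lemma}\label{lem:glue}
Fix $K>0$ and a finite set of pairs $(j,k)\in\bR\times\mathbb N_0$, closed under lowering $k$. Suppose that on every interval $[\delta/4,\delta]$, $\delta\le\delta_0$, a Banach space valued function is within $C\delta^K$ of some combination of the functions $\eps^j\ln^k\eps$. Then a single such combination approximates it on $(0,\delta_0]$ up to $O(\eps^{K-1})$. The constant depends only on the data above and on a bound for the function on $[\delta_0/4,\delta_0]$.
\end{lemma}

\begin{proof}
Rescaling and the equivalence of norms in finite dimensions give
\begin{equation}\label{eq:coeff}
\|c_{jk}\|\le C\delta^{-j}|\ln\delta|^C\sup_{\eps\in[\delta/2,\delta]}\Big\|\sum c_{j'k'}\,\eps^{j'}\ln^{k'}\eps\Big\|.
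\end{equation}
So the coefficients of the approximants for $\delta=2^{-i}\delta_0$ and $\delta=2^{-i-1}\delta_0$ differ by $O(i^C2^{-i(K-j)})$. For $j<K$ they converge at this rate. For $j\ge K$ they are $O(i^{C+1}2^{i(j-K)})$. Take the limits for $j<K$ and zero for $j\ge K$.
\end{proof}

The second lemma is a form of Weinberg's theorem \cite{Wei} with a full expansion. We consider finite-dimensional spaces with dilations $x\mapsto\lambda\cdot x$ that multiply each coordinate by $\lambda$ or by $\lambda^2$. Linear maps are required to commute with the dilations. A \emph{symbol} of order $d\in\bZ$ is a smooth function with a termwise differentiable expansion at infinity in smooth homogeneous functions of degrees $d,d-1,\dots$.

\begin{lemma}\label{lem:scaling}
Let $\pi_i:E\to E_i$, $0\le i\le s$, be linear maps, with $\pi_0$ onto. Let $w$ be a function on $E_0$, let $c_i$ be a symbol on $E_i$ for $i\ge1$, and let $\Phi$ be a Banach space valued Schwartz function on $E$. For each $K$ there are $N$ and a finite set of pairs $(j,k)\in\bZ\times\mathbb N_0$, depending only on $K$, the maps and the orders, such that for $\lambda\ge1$
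\[
\int_Ew(\pi_0x)\prod_{i=1}^sc_i(\pi_ix)\,\Phi(\lambda^{-1}\cdot x)\,dx=\sum_{j,k}\lambda^j(\ln\lambda)^k\int w\,b_{jk}+O(\lambda^{-K})\int|w|(1+|y|)^N.
\]
The $b_{jk}$ are smooth and independent of $w$. They are $O((1+|y|)^N)$ and have polynomially bounded derivatives. Each constant is controlled by finitely many seminorms of the $c_i$ and $\Phi$.
\end{lemma}

\begin{proof}
We use induction on $\dim E$. Suppose first that $E_0\ne0$, and write $x=x'+y$ with $x'\in\ker\pi_0$ and $y$ in a dilation invariant complement. Expand $\Phi$ in $\lambda^{-1}\cdot y$ by Taylor's formula. Since the symbols grow at most polynomially, the remainder is $O(\lambda^{-K})$ if the order is high enough. For fixed $y$ the functions $x'\mapsto c_i(\pi_ix'+\pi_iy)$ are given by translated symbols of the same orders. These depend smoothly on $y$, with polynomially bounded seminorms. The induction hypothesis on $\ker\pi_0$, integrated against $w$, gives the claim.

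Now let $E_0=0$. After restricting the symbols and dropping constant factors, we may assume that each $\pi_i$ is onto a nonzero space. Split each $c_i$ into finitely many symbols that are homogeneous outside a compact set, and a remainder with $N$ finite moments. A term containing a remainder is covered by the first case, with that remainder as $w$. This is not circular, because $N$ depends only on the orders of the other factors.

It remains to treat the integral $I(\lambda)$ in which each $c_i$ is homogeneous of degree $d_i$ outside a compact set. Let $\lambda^Q$ be the Jacobian of the dilation of $E$. By Euler's identity, $(\lambda\partial_\lambda-Q-\sum d_i)I$ is a sum of integrals in which one factor has compact support. These have expansions by the first case. Solving the differential equation gives the expansion of $I$.
\end{proof}

\section{Properties of the few-body kernels}\label{app:few}

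We prove Lemma~\ref{lem:few}. Let $a'=a_0\eps$. The difference of two Brownian motions has generator $2\Delta$. Started at $|x|>a'$, it first hits the ball of radius $a'$ at a time $\mathsf t$ with
\begin{equation}\label{eq:hit}
\mathbb P_x(\mathsf t\le t)=\frac{a'}{|x|}\operatorname{erfc}\frac{|x|-a'}{\sqrt{8t}}.
\end{equation}

\subsection{Proof of parts i) and ii)}

Let $x=x_1-x_2$ and $y=y_1-y_2$. The function $-U$ is the heat kernel of the centre of mass, times the mass of the relative paths from $x$ to $y$ that are killed by $V_\eps$. Such a path hits the ball in the first or in the second half of its time. So \eqref{eq:hit}, the strong Markov property and time reversal give the bound in i).

By \eqref{eq:hit}, the density of $\mathsf t$ is asymptotic to $8\pi a'G_{2t}(x)$. Started on the sphere of radius $a'$, the path is ever killed with probability $\eps/a'$, because its survival probability is the scattering solution $1-\eps/|x|$. By scaling and transience, the probability that this happens after time $\eps$, or after leaving the ball of radius $\sqrt\eps$, tends to zero. The path then reaches $y$ with density asymptotic to $G_{2(1-t)}(y)$. Hence the killed mass is asymptotic to $8\pi\eps\int_0^1G_{2t}(x)G_{2(1-t)}(y)\,dt$. This is the limit in i).

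For a forest $\mathsf F$ on $\{1,\dots,N\}$ and an edge $e=ij$, write $x_e=x_i-x_j$. Let $\mathsf h_{\mathsf F}(\bx)$ be the probability that, for independent Brownian motions started at $\bx$, every pair in $\mathsf F$ comes within distance $a'$ at some time. We claim that
\begin{equation}\label{eq:forest}
\mathsf h_{\mathsf F}(\bx)\le C\prod_{e\in\mathsf F}\frac\eps{|x_e|}.
\end{equation}
We use induction on $|\mathsf F|$. An edge with $|x_e|\le2a'$ can be dropped. Otherwise we stop at the first of the hitting times $\mathsf t_e$, and get
\[
\mathsf h_{\mathsf F}(\bx)\le\sum_{e\in\mathsf F}\bE\big[\mathsf h_{\mathsf F-e}(\bx(\mathsf t_e));\,\mathsf t_e<\infty\big].
\]
The differences along a forest are linearly independent. So, given the path $x_e(\cdot)$, the other $x_{e'}(\mathsf t_e)$ are jointly Gaussian, with covariance comparable to $\mathsf t_e$ and means within $C|x_e|$ of $x_{e'}$. The conditional expectation of $\prod_{e'}|x_{e'}(\mathsf t_e)|^{-1}$ is therefore at most $C\prod_{e'}|x_{e'}|^{-1}(1+|x_e|/\sqrt{\mathsf t_e})$. By \eqref{eq:hit}, $\bE[(1+|x_e|/\sqrt{\mathsf t_e})^N;\mathsf t_e<\infty]\le C\eps/|x_e|$. This proves \eqref{eq:forest}.

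Let $\mathsf T$ be a spanning tree of $\mathcal C$, and pick a collision time for each of its $N-1$ edges. One of $N$ equal open subintervals of $[0,1]$ contains none of these times. We bound the heat kernels over that subinterval by a constant and apply \eqref{eq:forest} on both sides. This gives
\[
|U_{\mathcal C}|\le C\sum_{\mathsf F\subset\mathsf T}\ \prod_{e\in\mathsf F}\frac\eps{|x_e|}\prod_{e\in\mathsf T\setminus\mathsf F}\frac\eps{|y_e|}.
\]
Also $|U_{\mathcal C}|\le Ce^{-c\operatorname{diam}^2}$, since some bridge must travel a distance comparable to the diameter. We take the geometric mean of the two bounds with weights $9/10$ and $1/10$. In a composite vertex the initial points are distinct variables, and so are the final points. By Cauchy--Schwarz the product of the singular factors is thus locally integrable, and $\|w\|_1\le C\eps^{9d/10}$. For $d=1$ we use part i). On the torus, $|U_{\mathcal C}|$ is at most the periodization of $|U_{\mathsf T}|$, so the same bounds hold.

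\subsection{Proof of part iii)}

One-body vertices contribute powers of $e^{\nu\eps}-1$ and free bridges. By Lemma~\ref{lem:glue} we may assume $\eps\in[\delta/4,\delta]$ and let the coefficients depend on $\delta$. Multiply $b$ by a bump function of integral one in one point of each composite vertex. By the Gaussian bound we may cut it off at distance $M=|\ln\delta|$. All Schwartz seminorms of $b$ are then bounded by powers of $M$. Writing $-\pp=(1-\pp)-1$, we are left with integrals of $e^{-H}(\bx,\by)\,b(\bx,\by)$ over a linear subspace of $\bR^{3N}\times\bR^{3N}$. Here $H=-\Delta+\sum_{e\in E}V_\eps(x_e)$ for some set $E$ of pairs.

Put $a=\sqrt\delta$ and $\lambda=a/\eps$. Then $e^{-H}(\bx,\by)=\lambda^{3N}e^{-\lambda^2H'}(\lambda\bx,\lambda\by)$, where $H'$ has the potential $V_a$ and \emph{does not depend on $\eps$}. It suffices to expand in $1/\lambda$, with constants bounded by powers of $M$.

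\emph{A finite Born series.} Cut $[0,\lambda^2]$ into slices at the points of an independent Poisson process of rate one. Write the Feynman--Kac weight as $\prod_i(1-k_i)$, with one factor for each slice and $k_i\in[0,1]$. Let $X$ be the number of slices in which some pair comes within distance $a_0a$. If we multiply out the product and keep the terms of order less than $J$, the error is at most $\binom XJ$, by Bonferroni's inequalities.

For Brownian motion with any starting point, the probability of such an approach during $[s,s+s']$ is at most $Ca\min\{s^{-1/2},(1+s')s^{-3/2}\}$. So the expected number of slices with an approach, the first slice excluded, is at most $Ca$. Let $\mathsf D$ be the operator that propagates through one slice with an approach. Let $\mathsf N$ propagate through any positive number of arbitrary slices, followed by one with an approach. On $L^\infty$ we have $\|\mathsf D\|\le1$ and $\|\mathsf N\|\le Ca$, and $\mathsf D^2\le\mathsf N$ as kernels. Hence
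\[
\bE\binom Xj\le\|(\mathsf D+\mathsf N)^j\|\le C(Ca)^{\lfloor j/2\rfloor}.
\]
For paths with both ends fixed, $X\le X_1+X_2$, where $X_i$ counts the approaches in one half of the time interval. We have $\binom XJ\le C\sum_i\sum_{J/2\le j\le J}\binom{X_i}j$, and the heat kernel over the other half is at most $C\lambda^{-3N}$. The truncation therefore changes $e^{-H}(\bx,\by)$ by $O(a^{J/4-1})$, which is negligible.

\emph{Expansion of each term.} Let $\mathsf K(t,\bx)=1(t>0)G_t(\bx)$ on $\bR\times\bR^{3N}$, and $\mathsf V(t)=1(t>0)e^{-t}(e^{t\Delta}-e^{-tH'})$. After averaging over the Poisson process, the term of order $j$ is the kernel of
\[
(-1)^j(1+\mathsf K)*\big[\mathsf V*(1+\mathsf K)\big]^{*j}
\]
at time $\lambda^2$, where $*$ is composition in space and convolution in time. By inclusion--exclusion, $\mathsf V=\sum_{\emptyset\ne E'\subset E}\pm\mathsf V_{E'}$, where in $\mathsf V_{E'}$ all pairs of $E'$ must collide. The kernel $\mathsf V_{E'}(t;\bx,\by)$ depends only on $t$, $\bx-\by$ and $(x_e)_{e\in E'}$. Uniformly in $a\le1$,
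\[
0\le\mathsf V_{E'}\le Ce^{-t/2}G_{2t}(\bx-\by)\exp\Big(-c\sum_{e\in E'}|x_e|\Big).
\]
We split $\mathsf K$ into a compactly supported part and a symbol for the parabolic dilation. We call the compactly supported parts and the $\mathsf V_{E'}$ short factors.

The time increments add up to $\lambda^2$. After a smooth partition of unity in the rescaled increments, a specified one is at least $c\lambda^2$. If it belongs to a short factor, the term is negligible. Otherwise that factor is $\lambda^{-3N}$ times a smooth function of the rescaled variables, and we eliminate its time and space increments. The other increments are independent coordinates. At negligible cost we cut them off at size $M$ in rescaled units.

We now have a power of $\lambda$ times an integral as in Lemma~\ref{lem:scaling}. The map $\pi_0$ collects the increments of the short factors and the differences $x_e$ on which they depend. Their product $w$ has all moments bounded on the range of $\pi_0$, uniformly in $a$. The lemma gives the required expansion. \qed

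\section{Bound on the reduced density matrices}\label{app:ruelle}

We prove Lemma~\ref{lem:ruelle}. Let $T=\lfloor c_1/\eps\rfloor$, with a small constant $c_1$ chosen below. Put $\xi_x=G_T(\cdot-x)$ and $\pp_*=\eps\sqrt T$. Since $L^2\ge T$, we have $G_t\le Ct^{-3/2}$ for $t\le4T$.

\subsection{Collisions of independent paths}

In this subsection the constants do not depend on $c_1$. Let $\omega_1,\omega_2,\dots$ be independent Brownian paths of $T$ bridges with initial density $\xi_0$. Given the paths, join two bridges of different paths independently with probability $\pp$. Let $\mathsf E_{ii'}$ be the event that some bridge of $\omega_i$ is joined to one of $\omega_{i'}$. By \eqref{eq:sausage} and \eqref{eq:expmom},
\begin{equation}\label{eq:cond}
\bE[\pp(\omega_1,\omega_2)\,|\,\omega_1]\le C\eps T^{-1/2}\nn(\omega_1).
\end{equation}
Thus $\mathbb P(\mathsf E_{12})\le C\pp_*$ and $\mathbb P(\mathsf E_{12}\cap\mathsf E_{13})\le C\pp_*^2$.

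For a lower bound, let $\pp_{st}$ refer to the bridges of $\omega_1$ and $\omega_2$ that start at even times $s$ and $t$. Their relative starting point has density at least $cT^{-3/2}$ on the unit ball. By Lemma~\ref{lem:few} i) and Fatou's lemma, $\sum\bE\,\pp_{st}\ge c\pp_*$. For $t'>t$, condition on $\omega_1$ and on $\omega_2$ up to time $t+1$. By \eqref{eq:sausage}, the conditional expectation of $\sum_{s'}\pp_{s't'}$ is at most $C(t'-t-1)^{-3/2}\eps\,\nn(\omega_1)$. With \eqref{eq:cond}, and the same argument for $s'>s$,
\[
\sum_{(s,t)\ne(s',t')}\bE\,\pp_{st}\pp_{s't'}\le C\eps^2T^{-1/2}\,\bE\,\nn(\omega_1)^2\le Cc_1\pp_*.
\]
By Bonferroni's inequality, $\mathbb P(\mathsf E_{12})\ge c\pp_*$ for small $c_1$.

We use Suen's inequality in the form \cite[Theorem 2]{Jan}. For events with a dependency graph, the probability that none occurs is at most $\exp(-\mu_1+\mu_2e^{2\mu_3})$. Here $\mu_1$ is the sum of their probabilities, $\mu_2$ is the sum of the joint probabilities of adjacent pairs, and $\mu_3$ is the largest sum of probabilities over the neighbours of one event. Let $\mathsf q_j$ be the probability that no two of $j$ paths are joined, and let $k=\lfloor c_2/\pp_*\rfloor$ with a small constant $c_2$. Then $\mathsf q_j\le e^{-c\pp_*j(j-1)}$ for $j\le k$. Since $(k-j)^2\ge k(k-2j)$,
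\begin{equation}\label{eq:q}
\mathsf q_{k-j}\le Ce^{-c_3(k-2j)}\qquad(0\le j\le k),
\end{equation}
with $c_3>0$ independent of $c_1$ and $\eps$.

\subsection{A closed inequality}

Ginibre's formula \cite{Gin} states that
\[
\gamma^{(j)}(\bx;\by)=\sum_{\pi\in S_j}\ \sum_{\ell_1,\dots,\ell_j\ge1}z^{\ell_1+\dots+\ell_j}\int\prod_i\bW^{\ell_i}_{x_i,y_{\pi(i)}}(d\omega_i)\,\mathsf r(\omega).
\]
Here $\mathsf r(\omega)$ is the expectation, in the interacting gas of closed loops, of the product of $1-\pp$ over all pairs of bridges of which at least one belongs to $\omega$. It depends only on the collection of bridges of $\omega$. If this collection is split into $\omega'$ and $\omega''$, then $\mathsf r(\omega)$ is at most $\mathsf r(\omega'')$ times the product of $1-\pp$ over any set of pairs in $\omega'$.

Define $\mathsf A$ by $\mathsf A^k=\langle a(\xi_0)^ka^*(\xi_0)^k\rangle$. It is finite by \eqref{eq:stable}. For $j\le k$ and arbitrary points,
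\begin{equation}\label{eq:holder}
\big\langle a^*(\xi_{y_1})\cdots a^*(\xi_{y_j})\,a(\xi_{x_1})\cdots a(\xi_{x_j})\big\rangle\le\mathsf A^j.
\end{equation}
Indeed, all kernels are nonnegative, so anti-normal ordering increases the left side. Anti-normally ordered expectations are moments of the Husimi probability measure. H\"older's inequality and translation invariance then give \eqref{eq:holder}.

We normal order $\mathsf A^k$ and use Ginibre's formula, counting each contraction as a path of length zero. A path with at most $2T$ bridges contributes at most $\sum_{0\le\ell\le2T}z^\ell G_{2T+\ell}(0)\le CT^{-1/2}$. From each of the $k-j$ longer paths we remove the first $2T$ bridges. Of their interactions we keep only those among the first $T$ bridges of different paths. These bridges give the factor $\mathsf q_{k-j}$. The next $T$ bridges are free and produce functions $\xi_x$, so the remaining paths are bounded by \eqref{eq:holder}. With \eqref{eq:q} and $\binom kjj!\le k^j$,
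\[
\mathsf A^k\le\sum_{j=0}^k\binom kj^2j!\,(CT^{-1/2})^j\,\mathsf q_{k-j}\,(z^{2T}\mathsf A)^{k-j}\le C\big(e^{-c_3}z^{2T}\mathsf A+CkT^{-1/2}\big)^k.
\]
Choose $c_1$ so small that $z^{2T}\le e^{c_3/2}$. Since $k$ is of order $\eps^{-1/2}$ and $kT^{-1/2}\le C$, taking the $k$-th root gives $\mathsf A\le C$.

Finally we apply Ginibre's formula to $\gamma^{(j)}(\bx;\by)$, $j\le k$. A path with at most $2T$ bridges contributes at most a constant. From each longer path we remove the first $T$ and the last $T$ bridges, and use \eqref{eq:holder}. This gives $\gamma^{(j)}\le\sum_i\binom ji^2i!\,C^j\le C^jj!$. \qed

\section{Properties of the propagators}\label{app:prop}

We prove Lemma~\ref{lem:prop}. The Fourier transform of $g_{\rm c}$ is $(e^{k^2}-1)^{-1}$. It differs from $k^{-2}e^{-k^2}$ by a Schwartz function, which proves the first claim.

From now on we measure lengths in units of $R$. Then $P=FF^*\in\mathfrak K$ is fixed. With $\varpi_r(k)=(e^{rk^2}-1)/r$ and $\varpi_0=k^2$, we have $B=(1+\varpi_r)^{-1}$ and $rD=r+(1-r)B$. These Fourier multipliers, and
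\[
Y_\sharp=(1-\chi(k))(1-B)^{-1}=(1-\chi(k))(1+\varpi_r^{-1}),
\]
have asymptotic power series in $r$ as operators on the Schwartz space and on $\mathfrak K$. The kernel $B-\theta P\ge0$ has mass $1-\theta$ and uniform exponential moments. So $Y$ is bounded on $L^\infty$ with weights $e^{c|x-x_0|}$, uniformly in $x_0$ and in small $r\ge0$.

We have $(1-B+\theta P)Y_\sharp=1-Q$ with $Q=\chi(k)-\theta PY_\sharp\in\mathfrak K$. Hence
\[
Y=Y_\sharp+Q^*Y=Y_\sharp+YQ.
\]
The first identity shows that $Y$ acts on the Schwartz space and on $\mathfrak K$, uniformly in $r$. Iterating $Y_r=Y_0+Y_r(B_r-B_0)Y_0$ then gives an asymptotic power series for $Y$, and hence for $\mathsf a_r=\theta rDYu$ and for $\cJ$. The second identity shows that $Y-Y_\sharp$ has such a series in $\mathfrak K$.

Since $(1-r)D+rD^2(1-B)^{-1}=(1-G)^{-1}=1+(r\varpi_r)^{-1}$, it follows that $r(\cG-1)-(1-\chi(k))\varpi_r^{-1}$ has a series in $\mathfrak K$. The kernel of $\varpi_r^{-1}$ is $Rg_{\rm c}(Rx)$. So for $S_r$ it remains to consider $(1-\chi(x))Rg_{\rm c}(Rx)$ minus the kernel of $\chi(k)\varpi_r^{-1}$. In the first term we may replace $Rg_{\rm c}(Rx)$ by $(4\pi|x|)^{-1}$, with an error smaller than any power of $r$ in the Schwartz space. In the second, $\varpi_r^{-1}-k^{-2}$ is smooth in $(k,r)$. What is left is a fixed Schwartz function.

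From $Y1=1/\theta$ we get $\cJ1=1$, and $\cJ\ge\theta F^*F$ entrywise. At $r=0$ and $k\ne0$, the resolvent identity gives $\mathcal E(k)=\theta/(1+\theta\mathsf g(k))$, where
\[
\mathsf g(k)=\sum_{l\in2\pi\bZ^3}|\hat u(k+l)|^2(1+|k+l|^{-2})=k^{-2}+O(1).
\]
Thus $\mathcal E(k)=k^2+O(|k|^4)$.

For $e_R$ we interpolate linearly between $P$ and the average of its translates, which is the multiplier $\overline P=|\hat u(k)|^2$. The arguments above apply uniformly to the corresponding operators $Y^{(s)}$, $0\le s\le1$. Let $\operatorname{tr}$ denote the trace per unit cell. Since $(1-(1-r)G)(1-B)=1-G$, we obtain from \eqref{eq:eR}
\[
e_R=R^3p_{\rm id}(0)-\int_{\bR^3}\ln\big(1+\theta|\hat u|^2(1+\varpi_r^{-1})\big)\frac{dk}{(2\pi)^3}-\theta\int_0^1\operatorname{tr}\big[Y^{(s)}(P-\overline P)\big]ds.
\]
Both integrals have asymptotic power series in $r$. \qed

\end{document}
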